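\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cM{\mathcal{M}}
\newcommand\cS{\mathcal{S}}
\newcommand\cC{\mathcal{C}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Optimal rate for degenerate Isaacs equations]
{On the optimal rate of convergence of monotone schemes for degenerate Isaacs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider possibly degenerate Isaacs equations in $\bR^d$ and monotone schemes with stencils of radius $h$. We prove that the best exponent $\gamma$ in a general error bound $O(h^\gamma)$ for Lipschitz solutions is of exact order $1/(1+\ln d)$. Thus an algebraic rate holds without convexity or ellipticity but, unlike the rate for Bellman equations, it cannot be independent of the dimension.
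\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\ge1$ and nonempty sets $A$ and $B$. The subject of this paper is the Isaacs equation
\begin{equation}\label{eq}
H[u]:=\sup_{\alpha\in A}\inf_{\beta\in B}
\big[a^{\alpha\beta}_{ij}D_{ij}u+b^{\alpha\beta}_iD_iu-c^{\alpha\beta}u+f^{\alpha\beta}\big]=0
\end{equation}
in $\bR^d$. The coefficients depend on $x$, repeated indices are summed, and $a^{\alpha\beta}=\sigma^{\alpha\beta}(\sigma^{\alpha\beta})^*$ may degenerate or vanish. We approximate \eqref{eq} by monotone schemes with stencils of radius $h$. For example, if the $\sigma^{\alpha\beta}$ are vectors, $b=0$, and $c=1$, one can use the semi-Lagrangian scheme (see \cite{CF,DJ})
\begin{equation}\label{SL}
\sup_{\alpha\in A}\inf_{\beta\in B}
\big[h^{-2}\Delta_{h\sigma^{\alpha\beta}}v+f^{\alpha\beta}\big]-v=0,
\end{equation}
where
$$
\Delta_\xi v(x)=v(x+\xi)+v(x-\xi)-2v(x).
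$$
We want to know for which $\gamma$ the error is always $O(h^\gamma)$. The answer is that, for Lipschitz solutions, the best $\gamma$ lies between two absolute multiples of $1/(1+\ln d)$.

Here is the background. Convergence of monotone schemes was proved by Barles and Souganidis \cite{BS}. For first-order equations the rate $h^{1/2}$ goes back to Crandall and Lions \cite{CL}. For second-order Bellman equations, in which only one extremum is present, rates were obtained by Krylov \cite{Kr00,Kr05} and by Barles and Jakobsen \cite{BJ02,BJ05}. Their exponents do not depend on $d$, and their proofs use convexity.

Without convexity, Caffarelli and Souganidis \cite{CS} obtained an algebraic rate for uniformly elliptic equations. Turanova \cite{Tu} and Krylov \cite{Kr15,Kr14} extended it to variable coefficients. These exponents come from regularity theory, depend on the ellipticity constants, and are not explicit. For degenerate nonconvex equations there are results in one dimension \cite{Ja04}, for obstacle problems for Bellman operators \cite{BMZ,Ja06}, and for nonlocal equations of order less than two \cite{BCJ}. The general degenerate second-order case is described as unresolved in the introduction of \cite{BCJ}; see also Section 7 of \cite{NSZ}. We have found in the literature neither an algebraic bound in that case nor a proof that the exponent must depend on $d$.

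We prove both, and the two bounds have the same order in $d$. Our setting is narrower than that of \cite{Kr14} in two respects: we work in the whole space, and $\sigma$ is Lipschitz continuous.

The proof of the upper bound for the error resembles that of Lemma 4.3 of Krylov \cite{Kr12}. There the variables are doubled and the penalty $|x-\bar x|^2$ is supplemented by a corrector. The corrector solves an extremal equation whose right-hand side is the discrepancy between the operators being compared, and it is small by the Alexandrov estimate. We let our corrector depend on the position and the gradient, and we make it solve a Monge--Amp\`ere equation whose right-hand side sits near the maximum points of the doubled problem. These points form a $d$-dimensional set in a $2d$-dimensional space, so a small corrector has large second derivatives there. This uncouples the two sets of variables in a quarter of all directions. After $O(1+\ln d)$ repetitions no direction is left.

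The lower bound reverses this process: multiplying the dimension by a constant lets us refine the step substantially with only a constant loss in the error. Comparing Hessians at pairs of points in order to manufacture an equation is an idea of Nadirashvili and Vl\u adu\c t \cite{NV}.

The results are stated in Section \ref{s.main}. Section \ref{s.MA} constructs the corrector. Section \ref{s.est} contains the central estimate, a quantitative form of the Jensen--Alexandrov argument behind the theorem on sums of \cite{CIL}. The two main theorems are proved in Sections \ref{s.up} and \ref{s.low}. A construction needed for the second one is postponed to Section \ref{s.app}.

\section{Main results}\label{s.main}

We write $B_R(x)$ for open balls and $B_R=B_R(0)$. The operator norm of a matrix is $\|\cdot\|$, and $|\sigma|^2=\operatorname{tr}\sigma\sigma^*$. Fix $K\ge1$ and $\kappa\in(0,1]$.

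\begin{assumption}\label{a.eq}
(i) Each of the functions $\sigma^{\alpha\beta},b^{\alpha\beta},c^{\alpha\beta},f^{\alpha\beta}$ is bounded by $K$ and has Lipschitz constant at most $K$, and $c^{\alpha\beta}\ge1$.

(ii) The function $u$ is a viscosity solution of \eqref{eq} with $|u|\le K$ and $|u(x)-u(y)|\le K|x-y|^\kappa$.
\end{assumption}

\begin{remark}
It is well known that under (i) there is a unique bounded continuous viscosity solution and that it is H\"older continuous. It is Lipschitz continuous if $\sigma$ and $b$ are independent of $x$ or if $\inf c$ is large enough (see \cite{IL,JK}). So (ii) only fixes the notation.
\end{remark}

Let $h,\rho\in[0,1]$ with $h>0$, and let $G_h\subset\bR^d$ be a nonempty closed set, for instance a grid. Suppose that a number $H_h[\phi](x)$ is defined for every function $\phi$ on $G_h$ and every $x\in G_h$.

\begin{assumption}\label{a.sch}
(i) If $\phi\le\chi$ on $G_h\cap\bar B_h(x)$ and $\phi(x)=\chi(x)$, then $H_h[\phi](x)\le H_h[\chi](x)$.

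(ii) For every polynomial $\phi$ of degree at most two and every $x\in G_h$,
$$
|H_h[\phi](x)-H[\phi](x)|\le\rho\big(1+|\phi(x)|+|D\phi(x)|+\|D^2\phi\|\big).
$$

(iii) The function $v$ is continuous on $G_h$, $|v|\le K$, and $H_h[v]=0$ on $G_h$.
\end{assumption}

These are the usual requirements of monotonicity, consistency, and stability. For finite-difference schemes of positive type $\rho$ is typically $O(h)$. For \eqref{SL} with $|\sigma^{\alpha\beta}|\le1$ we have $\rho=0$.

\begin{theorem}\label{t.up}
Let Assumptions \ref{a.eq} and \ref{a.sch} hold and set
$$
\gamma=\frac1{18+56\ln d}.
$$
Then, with $N$ depending only on $d,K$, and $\kappa$,
$$
\sup_{G_h}|u-v|\le N\big(h^{\gamma\kappa/(2-\kappa)}+\rho^{\kappa/2}\big).
$$
\end{theorem}

\begin{theorem}\label{t.low}
For every $d\ge1$ there is an equation \eqref{eq} with the following properties.

(i) The $\sigma^{\alpha\beta}$ are constant vectors, $b=0$, $c=1$, and Assumption \ref{a.eq} holds with $K=\kappa=1$.

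(ii) The solution $u$ is infinitely differentiable and has bounded second derivatives.

(iii) The bounded solutions $v_h$ of \eqref{SL} satisfy
$$
\limsup_{h\downarrow0}\,h^{-62/(1+\ln d)}\sup_{\bR^d}|v_h-u|=\infty.
$$
\end{theorem}

\begin{remark}
Let $\gamma^*(d)$ be the supremum of the exponents $\gamma$ for which the error is $O(h^\gamma)$ whenever our assumptions hold with a fixed $K$, $\kappa=1$, and $\rho=O(h)$. The two theorems give
$$
\frac1{56(1+\ln d)}\le\gamma^*(d)\le\frac{62}{1+\ln d}.
$$
We have not tried to optimize the constants, and Theorem \ref{t.low} is informative only for very large $d$. Also note that it concerns the scheme \eqref{SL}; we do not claim that every monotone scheme is that slow.
\end{remark}

\section{An auxiliary Monge--Amp\`ere equation}\label{s.MA}

In this and the next section $k\ge1$ is an integer, and $N$ and $\nu$, with or without indices, are positive constants depending only on $k$. For $\delta>0$ let $\Psi_\delta$ be the set of convex functions $\psi\in C^2(\bR^{2k})$ with $\psi(0)=0$ and $|D\psi|\le\delta$. Convergence in $\Psi_\delta$ means locally uniform convergence.

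We use the following theorem of Brenier and McCann (see Theorems 2.12 and 4.8 of \cite{Vi}). Let $g$ be a strictly positive probability density on $\bR^{2k}$ with finite second moments. Then there is a unique convex $\varphi$ with $\varphi(0)=0$ whose gradient carries $g\,dz$ to the uniform distribution on $B_\delta$. The density $D^2_{ac}\varphi$ of the absolutely continuous part of its Hessian satisfies
\begin{equation}\label{MA}
\det D^2_{ac}\varphi=|B_\delta|\,g\quad\text{(a.e.)}.
\end{equation}

\begin{lemma}\label{l.fix}
Let $\delta,r>0$ and let $\cC\subset\bR^{2k}$ be compact. Suppose that a nonempty closed set $Z(\psi)\subset\cC$ is given for each $\psi\in\Psi_\delta$, and that $z\in Z(\psi)$ whenever $\psi_n\to\psi$ and $Z(\psi_n)\ni z_n\to z$. Then there exist $\psi\in\Psi_\delta$ and a probability measure $\mu$ on $Z(\psi)$ such that, for all $z,w\in\bR^{2k}$,
\begin{equation}\label{psi1}
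D^2\psi(z)\le(\delta/r)I,\qquad D^2\psi(z+w)\ge e^{-|w|/r}D^2\psi(z),
\end{equation}
\begin{equation}\label{psi2}
\det D^2\psi(z)\ge\nu(\delta/r)^{2k}\mu(\bar B_r(z)).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be the probability density proportional to $e^{-|z|/r}$. For a probability measure $\mu$ on $\cC$, let $\varphi_\mu$ be the function $\varphi$ corresponding to $g=\mu*\zeta$, and set
$$
\psi_\mu=\varphi_\mu*\zeta-(\varphi_\mu*\zeta)(0).
$$
Since $|D\varphi_\mu|\le\delta$ and $|D\zeta|=\zeta/r$, we have $\psi_\mu\in\Psi_\delta$, and the first inequality in \eqref{psi1} holds. The second one holds because $D^2\varphi_\mu$ is a nonnegative matrix-valued measure and $\zeta(z+w)\ge e^{-|w|/r}\zeta(z)$. By \eqref{MA} and the concavity of $\det^{1/(2k)}$,
$$
\big(\det D^2\psi_\mu(z)\big)^{1/(2k)}\ge
\int_{B_r}\big(|B_\delta|\,g(z-w)\big)^{1/(2k)}\zeta(w)\,dw.
$$
Here $g(z-w)\ge\nu r^{-2k}\mu(\bar B_r(z))$, and \eqref{psi2} follows. It remains to find $\mu$ concentrated on $Z(\psi_\mu)$.

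If $\mu_n\to\mu$ weakly, then $\mu_n*\zeta\to\mu*\zeta$ in $L_1$. Every subsequence of $\varphi_{\mu_n}$ has a further subsequence converging locally uniformly to a convex function, with gradients converging almost everywhere. By uniqueness the limit is $\varphi_\mu$. Hence $\psi_{\mu_n}\to\psi_\mu$, and every neighborhood of $Z(\psi_\mu)$ contains $Z(\psi_{\mu_n})$ for large $n$.

Therefore the map assigning to $\mu$ the set of all probability measures on $Z(\psi_\mu)$ has a closed graph. Its values are nonempty convex subsets of the weakly compact convex set of probability measures on $\cC$. By the Kakutani--Fan--Glicksberg theorem \cite{Gl} it has a fixed point.
\end{proof}

\section{Main estimate for semiconvex functions}\label{s.est}

We say that $\phi$ touches $U$ from above at $x$ with radius $r$ if $U\le\phi$ in $\bar B_r(x)$ and $U(x)=\phi(x)$. Touching from below is defined similarly. This section is devoted to the following theorem.

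\begin{theorem}\label{t.sums}
Let $R>0$ and $\delta\in(0,1]$. Let $U,V$ be continuous functions on $\bar B_R\subset\bR^k$ such that $U+|x|^2/2$ is convex, $V-|x|^2/2$ is concave, and
$$
U(0)=V(0),\qquad U(x)-V(x)\le\delta|x|^2.
$$
Then there are points $x,y\in\bar B_{R/2}$ and polynomials $\phi,\chi$ of degree at most two such that
$$
D^2\phi\le D^2\chi+N\delta I,
$$
$\phi$ touches $U$ from above at $x$, and $\chi$ touches $V$ from below at $y$, both with radius
$$
r=\nu R\,\delta^{8+28\ln k}\qquad(\nu\le1/2).
$$
\end{theorem}

Replacing $U$ and $V$ by $R^{-2}U(R\,\cdot)$ and $R^{-2}V(R\,\cdot)$, we may take $R=1$. After subtracting a common affine function we have $U(0)=V(0)=0$ and $U\ge-|x|^2/2$. Then $V\ge-3|x|^2/2$, so by semiconcavity $V\le|x|^2/2$. Consequently
\begin{equation}\label{quad}
|U(x)|,\ |V(x)|\le3|x|^2/2.
\end{equation}
This proves the theorem, with $x=y=0$, if $\delta$ is bounded below. We therefore assume that $\delta$ is as small as we need, depending only on $k$. It also follows that $U$ and $V$ have a Lipschitz constant $N_1$ in $\bar B_{1/2}$.

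For $\psi\in\Psi_\delta$ introduce the penalty
$$
\Phi_\psi(x,y)=\frac\delta2|x-y|^2+\max_{p\in\bR^k}
\Big[p\cdot(x-y)-\frac\delta2|p|^2-\psi\Big(\frac{x+y}2,p\Big)\Big].
$$
The maximum is attained at a unique $p=p_\psi(x,y)$, and $|p|\le1+|x-y|/\delta$. Both $\Phi_\psi$ and $p_\psi$ are jointly continuous in $(\psi,x,y)$. Let $U_1=U-N_2\delta|x|^2$, where $N_2$ is chosen below. Let $\cM(\psi)$ be the set of maximum points of
\begin{equation}\label{dbl}
U_1(x)-V(y)-\Phi_\psi(x,y)
\end{equation}
in $\bar B_{1/2}\times\bar B_{1/2}$, and set
$$
Z(\psi)=\big\{\big((x+y)/2,p_\psi(x,y)\big):(x,y)\in\cM(\psi)\big\}.
$$
These sets satisfy the hypotheses of Lemma \ref{l.fix}.

\begin{lemma}\label{l.max}
One can choose $N_2$ so that the following holds for every $\psi\in\Psi_\delta$.

(i) If $(x,y)\in\cM(\psi)$, then $|x|,|y|\le1/16$, $U_1$ is differentiable at $x$, and $V$ is differentiable at $y$. Let $z$ be the corresponding point of $Z(\psi)$, and let $\tilde U,\tilde V,\tilde\psi$ be the first-order Taylor remainders of $U_1,V,\psi$ at $x,y,z$. Then, for $|\xi|,|\eta|\le1/4$,
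\begin{multline}\label{rem}
-|\xi|^2-|\eta|^2\le\tilde U(\xi)-\tilde V(\eta)\\
\le\frac\delta2|\xi-\eta|^2+\max_\pi\Big[\pi\cdot(\xi-\eta)-\frac\delta2|\pi|^2
-\tilde\psi\Big(\frac{\xi+\eta}2,\pi\Big)\Big].
\end{multline}

(ii) For any $r\in(0,1]$ the set $Z(\psi)$ is a union of at most $N(\delta r)^{-k}$ closed sets of diameter at most $r$.
\end{lemma}

\begin{proof}
(i) Taking $p$ of length $N_1+1$ in the direction of $x-y$, we get $\Phi_\psi\ge(N_1+1)|x-y|-N\delta$. Hence \eqref{dbl} is at most
$$
(1-N_2)\delta|x|^2-|x-y|+N\delta,
$$
with $N$ independent of $N_2$. At $(0,0)$ it is at least $-\delta/2$. So $|x|,|y|\le1/16$ on $\cM(\psi)$ if $N_2$ is large and $\delta$ is small. We also assume that $U_1+|x|^2$ is convex.

Write $D\psi=(D'\psi,D''\psi)$ according to the two arguments of $\psi$. With $p=p_\psi(x,y)$ we have
\begin{equation}\label{opt}
x-y=\delta p+D''\psi(z).
\end{equation}
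Set
\begin{equation}\label{PQ}
P=p+\delta(x-y)-\tfrac12D'\psi(z),\qquad Q=p+\delta(x-y)+\tfrac12D'\psi(z).
\end{equation}
Substitute $p+\pi$ for $p$ in the definition of $\Phi_\psi(x+\xi,y+\eta)$ and use \eqref{opt}. We find that
$$
\Phi_\psi(x+\xi,y+\eta)-\Phi_\psi(x,y)-P\cdot\xi+Q\cdot\eta
$$
equals the right-hand side of \eqref{rem}, which is at most $|\xi-\eta|^2/\delta$ because $\tilde\psi\ge0$. Since $(x,y)$ is a maximum point, a paraboloid with slope $P$ touches $U_1$ from above at $x$. Likewise, one with slope $Q$ touches $V$ from below at $y$. By semiconvexity and semiconcavity,
$$
P=DU_1(x),\quad Q=DV(y),\quad \tilde U(\xi)\ge-|\xi|^2,\quad\tilde V(\eta)\le|\eta|^2.
$$
This proves \eqref{rem}.

(ii) For $\xi=\eta$ the right-hand side of \eqref{rem} is nonpositive. Thus
\begin{equation}\label{sand}
-|\xi|^2\le\tilde U(\xi)\le\tilde V(\xi)\le|\xi|^2.
\end{equation}
We now use a Minty-type argument, as in \cite{MPW}. Take two points of $\cM(\psi)$, labeled $1$ and $2$. Let $\xi,\eta,\pi,a,b$ be the increments of $x,y,p,P,Q$ from the first to the second. We have
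$$
a\cdot w=\tilde U^{(1)}(\xi+w)-\tilde U^{(1)}(\xi)-\tilde U^{(2)}(w).
$$
Taking $|w|=|\xi|$ and using \eqref{sand}, we get $|a|\le6|\xi|$. In the same way $|b|\le6|\eta|$.

By \eqref{opt} and \eqref{PQ}, the increment of $D\psi(z)$ is $(b-a,\xi-\eta-\delta\pi)$, and $\pi=(a+b)/2-\delta(\xi-\eta)$. The monotonicity of $D\psi$ gives
$$
0\le(b-a)\cdot\frac{\xi+\eta}2+(\xi-\eta)\cdot\pi
=b\cdot\xi-a\cdot\eta-\delta|\xi-\eta|^2.
$$
Hence $\delta|\xi-\eta|^2\le12|\xi|\,|\eta|$, which implies $|\eta|\le48|\xi|/\delta$. It follows that
$$
|z^{(2)}-z^{(1)}|\le N|x^{(2)}-x^{(1)}|/\delta.
$$
So $Z(\psi)$ is the image of a compact subset of $\bar B_{1/16}\subset\bR^k$ under a map with Lipschitz constant $N/\delta$, and (ii) follows.
\end{proof}

\begin{lemma}\label{l.quarter}
There exist points $x,y\in\bar B_{1/16}$, a subspace $E\subset\bR^k$ with $\dim E\ge k/4$, and a symmetric matrix $M$ with $Mt\cdot t=0$ for $t\in E^\perp$, such that the functions
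\begin{align*}
\hat U(\xi)&=U(x+\xi)-U(x)-DU(x)\cdot\xi-\tfrac12M\xi\cdot\xi,\\
\hat V(\eta)&=V(y+\eta)-V(y)-DV(y)\cdot\eta-\tfrac12M\eta\cdot\eta
\end{align*}
are well defined and satisfy, with $r_0=\nu\delta^7$ and $N_3\ge1$,
\begin{equation}\label{flat}
\hat U(\xi)-\hat V(\eta)\le N_3\delta(|\xi|^2+|\eta|^2)
\quad\text{if}\quad|\xi|,|\eta|\le2r_0,\ \ \xi-\eta\in E.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l.fix} with $r=\nu_1\delta^6$, where $\nu_1\le1$ is chosen below. By Lemma \ref{l.max} (ii) there is $z\in Z(\psi)$ with $\mu(\bar B_r(z))\ge(\delta r)^k/N$. For $S=D^2\psi(z)$ this gives
\begin{equation}\label{det}
S\le(\delta/r)I,\qquad\det S\ge\delta^{3k}r^{-k}/N.
\end{equation}
Let $(x,y)\in\cM(\psi)$ correspond to $z$. For $\Lambda\ge24$ let $E_\Lambda\subset\bR^{2k}$ be spanned by the eigenvectors of $S$ with eigenvalues at least $\Lambda$. By \eqref{psi1}, for $|w|\le r$ and $g=(g',g'')\in E_\Lambda$,
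$$
\tilde\psi(w)\ge\tfrac16Sw\cdot w\ge g\cdot w-\frac3{2\Lambda}|g|^2.
$$

Since $\tilde\psi\ge0$, the two inequalities in \eqref{rem} show that the maximizing $\pi$ satisfies $|\pi|\le N(|\xi|+|\eta|)/\delta$. Put $r_0=\delta r/N$ with $N$ large. If $|\xi|,|\eta|\le2r_0$, we may then use the last estimate with $w=((\xi+\eta)/2,\pi)$. If in addition $\xi-\eta=g''$, the terms linear in $\pi$ cancel and we get
\begin{equation}\label{key}
-|\xi|^2-|\eta|^2\le\tilde U(\xi)-\tilde V(\eta)
\le\frac\delta2|g''|^2-g'\cdot\frac{\xi+\eta}2+\frac3{2\Lambda}|g|^2.
\end{equation}
Take $g$ small and $(\xi+\eta)/2=g'/4$. Then \eqref{key} yields $|g'|^2/8\le|g''|^2+|g|^2/16$. Therefore
\begin{equation}\label{graph}
|g'|\le5|g''|\qquad\text{on }E_{24}.
\end{equation}
In particular, at most $k$ eigenvalues of $S$ are at least $24$.

Now let $\Lambda=24/\delta$, so that $\Lambda\le\delta/r$. If $\dim E_\Lambda<k/2$, then
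$$
\det S\le24^k(\delta/r)^{k/2}(24/\delta)^{k/2}\le Nr^{-k/2}.
$$
Together with \eqref{det} this gives $\nu_1^{-k/2}\le N$, where $N$ is independent of $\nu_1$. We fix $\nu_1$ so small that this fails. Then $\dim E_\Lambda\ge k/2$.

By \eqref{graph}, $E_\Lambda=\{(-Le,e):e\in E''\}$, where $E''\subset\bR^k$ is a subspace of dimension at least $k/2$ and $L:E''\to\bR^k$ is linear with $\|L\|\le5$. Let $E$ be a maximal subspace of $E''$ on which the skew form $Le_1\cdot e_2-Le_2\cdot e_1$ vanishes. Then $\dim E\ge\frac12\dim E''\ge k/4$. There is a symmetric $M$ that coincides with $L$ on $E$ and whose quadratic form vanishes on $E^\perp$. If $g''=\xi-\eta\in E$, then
$$
-g'\cdot\frac{\xi+\eta}2=\tfrac12M\xi\cdot\xi-\tfrac12M\eta\cdot\eta,
\qquad\frac3{2\Lambda}|g|^2\le2\delta|\xi-\eta|^2.
$$
Now \eqref{flat} follows from \eqref{key}, since $U-U_1=N_2\delta|x|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sums}]
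We argue by induction on $k$, using the objects from Lemma \ref{l.quarter}. If $E=\bR^k$, which is always so for $k=1$, take $\eta=0$ and then $\xi=0$ in \eqref{flat}. This gives the assertion with radius $r_0$.

Otherwise $k':=\dim E^\perp\in[1,3k/4]$. For $t\in E^\perp$ with $|t|\le r_0$ define
$$
U'(t)=\max_s\big[\hat U(t+s)-2N_3\delta|s|^2\big],\qquad
V'(t)=\min_s\big[\hat V(t+s)+2N_3\delta|s|^2\big],
$$
where $s$ runs over $E\cap\bar B_{r_0}$. The function $M(t+s)\cdot(t+s)$ is affine in $t$. Hence $U'+|t|^2/2$ is convex and $V'-|t|^2/2$ is concave. By \eqref{flat}, $U'-V'\le2N_3\delta|t|^2$. Also $U'(0)\ge0\ge V'(0)$, so $U'(0)=V'(0)$.

If $s$ is a maximizer for $U'(t)$, then by \eqref{flat}
$$
-\tfrac12|t|^2\le\hat U(t)\le\hat U(t+s)-2N_3\delta|s|^2
\le\tfrac12|t|^2+2N_3\delta|t|^2-N_3\delta|s|^2.
$$
Since $\delta$ is small, $|s|\le r_0/2$ whenever $|t|\le\delta r_0$. The same holds for the minimizers defining $V'$.

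Apply the induction hypothesis to $U',V'$, with $\delta r_0$ in place of $R$ and $2N_3\delta$ in place of $\delta$. We obtain points $t_1,t_2$ and polynomials $\phi',\chi'$ with $D^2\phi'\le D^2\chi'+N\delta I$. They touch $U'$ at $t_1$ and $V'$ at $t_2$ with a radius $r\le r_0/2$ such that
$$
r\ge\nu\,\delta^8\,\delta^{8+28\ln k'}\ge\nu\,\delta^{8+28\ln k}.
$$
Here we used $28\ln(4/3)>8$. Let $s_1$ and $s_2$ be optimal for $U'(t_1)$ and $V'(t_2)$. Then $\phi'(t)+2N_3\delta|s|^2$ touches $\hat U$ from above at $t_1+s_1$, and $\chi'(t)-2N_3\delta|s|^2$ touches $\hat V$ from below at $t_2+s_2$, both with radius $r$. Returning to $U$ and $V$ adds the same matrix $M$ to both Hessians. The new points $x+t_1+s_1$ and $y+t_2+s_2$ lie in $\bar B_{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{t.up}}\label{s.up}

Here $N$ depends only on $d,K,\kappa$. We estimate $u-v$ from above. The opposite estimate follows by applying the same argument to $-u$ and $-v$, because the order of $\sup$ and $\inf$ plays no role below.

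Take $\nu$ from Theorem \ref{t.sums} with $k=d$, and set
$$
\eps=(2h/\nu)^\gamma+\rho^{1-\kappa/2},\qquad\delta=\eps^2,\qquad
r=\nu\delta^{9+28\ln d}=\nu\eps^{1/\gamma}\ge2h.
$$
Since $|u-v|\le2K$, we may assume that $\eps$ is small. Introduce the usual convolutions
$$
U(x)=\max_{x'\in\bR^d}\Big[u(x')-\frac{|x-x'|^2}{2\eps}\Big],\qquad
V(y)=\min_{y'\in G_h}\Big[v(y')+\frac{|y-y'|^2}{2\eps}\Big].
$$
The function $\eps U+|x|^2/2$ is convex and $\eps V-|x|^2/2$ is concave.

Fix $x_0\in G_h$ and $\tau\in(0,\eps^2]$ with $\tau|x_0|^2\le\eps$. Let $z$ be a maximum point of $U-V-\tau|x|^2$. Then
\begin{equation}\label{z}
U(z)-V(z)\ge u(x_0)-v(x_0)-\eps,\qquad\tau|z|\le N\eps.
\end{equation}
The functions
$$
\eps\big[U(z+\xi)-U(z)-2\tau z\cdot\xi\big],\qquad\eps\big[V(z+\xi)-V(z)\big]
$$
of $\xi$ satisfy the hypotheses of Theorem \ref{t.sums} for every $R$. We use $R=\delta$. This gives $x,y\in B_\delta(z)$, vectors $P,Q$, and a symmetric $M$ such that, for $|\zeta|\le r$,
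\begin{equation}\label{touch}
\begin{aligned}
U(x+\zeta)&\le U(x)+P\cdot\zeta+\tfrac12M\zeta\cdot\zeta+N\eps|\zeta|^2,\\
V(y+\zeta)&\ge V(y)+Q\cdot\zeta+\tfrac12M\zeta\cdot\zeta.
\end{aligned}
\end{equation}
By semiconvexity and semiconcavity, $\eps\|M\|\le2$.

By \eqref{quad}, the first-order Taylor remainders of $U$ and $V$ at $z$ are at most $2|\xi|^2/\eps$ in absolute value. Combine this with
$$
U(x+w)\ge U(x)+P\cdot w-|w|^2/(2\eps),\qquad|w|=\delta.
$$
We get $|P-DU(z)|\le N\delta/\eps=N\eps$, and similarly $|Q-DV(z)|\le N\eps$. Since $DU(z)-DV(z)=2\tau z$, it follows that $|P-Q|\le N\eps$.

The extrema defining $U(x)$ and $V(y)$ are attained at $\hat x=x+\eps P$ and $\hat y=y-\eps Q\in G_h$. From $U(x)\ge u(x)$ we get $|\hat x-x|^{2-\kappa}\le2K\eps$. Consequently
\begin{equation}\label{close}
\eps|P|+\eps|Q|+|\hat x-\hat y|\le N\eps^{1/(2-\kappa)}.
\end{equation}
In particular, $|DU(z)|,|DV(z)|\le N/\eps$, and by \eqref{z}
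\begin{equation}\label{val}
u(\hat x)-v(\hat y)\ge U(x)-V(y)\ge u(x_0)-v(x_0)-N\eps.
\end{equation}

Next we transfer \eqref{touch} to $u$ and $v$. For all $\xi$ and $|\zeta|\le r$,
\begin{align*}
u(\hat x+\xi)&\le U(x+\zeta)+\frac{|\eps P+\xi-\zeta|^2}{2\eps}\\
&\le u(\hat x)+P\cdot\xi+\tfrac12M\zeta\cdot\zeta+\frac{|\xi-\zeta|^2}{2\eps}+N\eps|\zeta|^2.
\end{align*}
Take $|\xi|\le r/2$ and $\zeta=\xi-\eps M\xi/3$. Treat $v$ in the same way, with $\zeta=\xi+\eps M\xi/3$. Since $\eps\|M\|\le2$ and $h\le r/2$, we obtain for $|\xi|\le h$
\begin{align*}
u(\hat x+\xi)&\le\phi(\hat x+\xi):=u(\hat x)+P\cdot\xi+\tfrac12X\xi\cdot\xi,
&X&=M-\tfrac\eps3M^2+N\eps I,\\
v(\hat y+\xi)&\ge\chi(\hat y+\xi):=v(\hat y)+Q\cdot\xi+\tfrac12Y\xi\cdot\xi,
&Y&=M+\tfrac\eps3M^2,
\end{align*}
the second inequality holding when $\hat y+\xi\in G_h$. Because
$$
M\xi\cdot\xi-M\eta\cdot\eta=(M\xi+M\eta)\cdot(\xi-\eta),
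$$
for all $\xi,\eta\in\bR^d$ we have
\begin{equation}\label{XY}
X\xi\cdot\xi-Y\eta\cdot\eta\le\frac3{2\eps}|\xi-\eta|^2+N\eps|\xi|^2.
\end{equation}

As $u$ is a viscosity subsolution, $H[\phi](\hat x)\ge0$. By Assumption \ref{a.sch},
$$
0=H_h[v](\hat y)\ge H_h[\chi](\hat y)\ge H[\chi](\hat y)-N\rho/\eps.
$$
Subtract these inequalities, and apply \eqref{XY} to the columns of $\sigma^{\alpha\beta}(\hat x)$ and $\sigma^{\alpha\beta}(\hat y)$. If $u(\hat x)\ge v(\hat y)$, the condition $c\ge1$ gives
$$
u(\hat x)-v(\hat y)\le N\Big(\frac{|\hat x-\hat y|^2}\eps+|\hat x-\hat y|(1+|P|)+|P-Q|+\eps+\frac\rho\eps\Big).
$$
If $u(\hat x)<v(\hat y)$, this is trivial. By \eqref{close} and \eqref{val},
$$
u(x_0)-v(x_0)\le N\big(\eps^{\kappa/(2-\kappa)}+\rho/\eps\big)
\le N\big(h^{\gamma\kappa/(2-\kappa)}+\rho^{\kappa/2}\big).
$$
Since $x_0\in G_h$ was arbitrary, the proof is complete.\qed

\section{Proof of Theorem \ref{t.low}}\label{s.low}

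The following object certifies an error of order $\delta$ at step $h$.

\begin{definition}\label{d.pair}
Let $\delta,h\in(0,1/4]$ and $M\ge1$. A \emph{$(\delta,h,M)$-pair} in $\bR^k$ consists of $u\in C_0^\infty(B_1)$ and a function $w$ on $\bR^k$, not necessarily continuous, such that

(a) $u(0)=0$, $Du(0)=0$, $|Du|\le1$, and $\|D^2u\|\le M$;

(b) $0\le w\le\delta$, $w(0)\ge\delta/2$, and $w=0$ outside $B_1$;

(c) whenever $w(x)>0$ and $|x-y|\le\delta$, there is $\xi\in\bar B_h$ with
$$
\Delta_\xi(u+w)(x)\ge D^2u(y)\xi\cdot\xi+\delta h^2.
$$
\end{definition}

The next lemma is proved in Section \ref{s.app}.

\begin{lemma}\label{l.step}
For each $k\ge1$ there are constants $N,N'\ge1$ with the following property. Let $n\ge N$ be an integer. Suppose that there is a $(\delta,h,M)$-pair in $\bR^k$ with
\begin{equation}\label{param}
M\le n^3,\qquad h\le n^{-8},\qquad Nh^2\le\delta\le n^{-9}.
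\end{equation}
Then there is a $(\delta/N',h/n,N'(M+n^2))$-pair in $\bR^{36k+40}$.
\end{lemma}

Set $k_0=1$ and $k_{J+1}=36k_J+40$. By induction $k_J+2\le3\cdot36^J$.

\begin{lemma}\label{l.pairs}
For each $J\ge0$ there are constants $N_J,N_J'\ge1$ such that, for all large integers $n$, there is an $(n^{-15}/N_J,\,n^{-8-J},\,N_J'n^2)$-pair in $\bR^{k_J}$.
\end{lemma}

\begin{proof}
These parameters satisfy \eqref{param} for large $n$. So by Lemma \ref{l.step} it suffices to treat $J=0$. Fix $\varphi\in C_0^\infty(-2,2)$ with $\varphi(x)=x^4$ on $[-1,1]$, and $c\in(0,1]$ with $c|\varphi'|\le1$. Take
$$
h=n^{-8},\quad\delta=cn^{-15}/17,\quad
u(x)=cn^{-1}\varphi(nx),\quad w(x)=\delta(1-4n^2x^2)_+.
$$
Conditions (a) and (b) are clear. If $|x|<1/(2n)$ and $|x-y|\le\delta$, then
\begin{gather*}
\Delta_hu(x)=u''(x)h^2+2cn^3h^4,\qquad|u''(x)-u''(y)|\le24n^2\delta,\\
\Delta_hw(x)\ge-8n^2\delta h^2.
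\end{gather*}
Since $2cn^3h^2=34n^2\delta$, condition (c) holds with $\xi=h$.
\end{proof}

Now let $J$ be the largest integer with $k:=k_J\le d$. Then $d<3\cdot36^{J+1}$, and hence
\begin{equation}\label{J}
1+\ln d\le3.6\,(J+8).
\end{equation}
We construct the equation in $\bR^k$; the other $d-k$ variables are dummy. For large $n$ let $(u_n,w_n)$ be the pair from Lemma \ref{l.pairs}, translated by $3ne_1$, and let $\delta_n,h_n,M_n$ be its parameters. Put
$$
\theta_n=\frac1{4M_n},\qquad u=\sum_n\theta_nu_n.
$$
The terms have disjoint supports. So $u$ is smooth and $|u|,|Du|,\|D^2u\|\le1/4$.

Let $B=\bR^k$. Let $A$ consist of the points of all the sets $\{w_n>0\}$ and of one more element $\alpha_0$. Set $\sigma^{\alpha_0\beta}=0$ and $f^{\alpha_0\beta}=u$. Suppose that $w_n(\alpha)>0$. If $|\alpha-\beta|\le\delta_n$, take $\xi$ from Definition \ref{d.pair} (c) with $x=\alpha$ and $y=\beta$, and set
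$$
\sigma^{\alpha\beta}=\xi/h_n,\qquad
g^{\alpha\beta}=D^2u(\beta)\sigma^{\alpha\beta}\cdot\sigma^{\alpha\beta}+\theta_n\delta_n.
$$
Otherwise set $\sigma^{\alpha\beta}=0$ and $g^{\alpha\beta}=0$. In both cases define
$$
f^{\alpha\beta}(x)=u(x)-g^{\alpha\beta}+\theta_n(\delta_n-|x-\alpha|)_+.
$$
Then Assumption \ref{a.eq} (i) holds with $K=1$.

For any $x$ and $\alpha$, the choice $\beta=x$ gives
$$
D^2u(x)\sigma^{\alpha\beta}\cdot\sigma^{\alpha\beta}+f^{\alpha\beta}(x)\le u(x).
$$
For $\alpha=\alpha_0$ we have equality for every $\beta$. Thus $u$ is a classical solution of \eqref{eq}.

The scheme \eqref{SL} can be written as $v=Tv$, where
$$
Tv(x)=\frac1{2+h^2}\sup_{\alpha}\inf_{\beta}
\big[v(x+h\sigma^{\alpha\beta})+v(x-h\sigma^{\alpha\beta})+h^2f^{\alpha\beta}(x)\big].
$$
This is a monotone contraction on the space of all bounded functions. It preserves the class of functions bounded by $1$ and having Lipschitz constant at most $1$. Hence the bounded solution $v_h$ exists, is unique, and satisfies Assumption \ref{a.sch} (iii). Moreover, $\underline v\le v_h$ for any bounded $\underline v$ with $\underline v\le T\underline v$.

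We check that $\underline v=u+\theta_nw_n$ has this property for $h=h_n$. At points where $w_n=0$, use $\alpha=\alpha_0$. If $w_n(x)>0$, use $\alpha=x$. Then for every $\beta$ we have $h^{-2}\Delta_{h\sigma^{\alpha\beta}}\underline v(x)\ge g^{\alpha\beta}$, and so
$$
h^{-2}\Delta_{h\sigma^{\alpha\beta}}\underline v(x)+f^{\alpha\beta}(x)
\ge u(x)+\theta_n\delta_n\ge\underline v(x).
$$
Therefore, with $N$ independent of $n$,
$$
\sup(v_{h_n}-u)\ge\theta_n\delta_n/2=n^{-17}/N=h_n^{17/(J+8)}/N.
$$
By \eqref{J}, $17/(J+8)<62/(1+\ln d)$, and Theorem \ref{t.low} follows.\qed

\section{Refining the step by adding variables}\label{s.app}

It remains to prove Lemma \ref{l.step}. Let $(u,w)$ be the given pair. The constants $N$ depend only on $k$, and $n$ and $\delta/h^2$ are assumed to be larger than any such constant that we meet.

The idea is to place copies of the pair in many cubes of unit size and to connect them so that a martingale crosses about $n^2$ cubes before it travels a distance $n$. After rescaling by $n$ the gains add up to an amount of order $\delta$, while the step becomes $h/n$. The gradient of the new function $u$ changes at each crossing. Additional variables keep apart the cubes that carry different gradients.

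For an interval of length at least $1$ put
$$
[a,b]_h=\{a,b\}\cup[a+h/2,b-h/2].
$$
We will use the following property.

\smallskip
$(*)$ If $t\in[a,b]_h$ is not an endpoint, there is $\tau\in[h/2,h]$ such that $t\pm\tau\in[a,b]_h$.
\smallskip

\noindent Indeed, let $\tau$ be the distance from $t$ to the nearest endpoint if this distance is at most $h$, and let $\tau=h/2$ otherwise.

Set $l=4k+3$, $\vartheta=1/(64l)$, and $Q=[-2,2]_h^l$. The points of $\{-2,2\}^l$ are called vertices. We first put the pair inside $Q$.

\begin{lemma}\label{l.box}
There exist a polynomial $\Gamma$ on $\bR^l$ with integer coefficients depending only on $k$, a function $U\in C^\infty(\bR^l)$, and a function $W$ on $Q$ such that

(i) $U(0)=0$, $DU(0)=0$, and $U=\Gamma$ for $|X|_\infty\ge1$; on $[-5,5]^l$ we have $|U|+|DU|\le N$ and $\|D^2U\|\le NM$;

(ii) $W\le\delta$, $W(0)\ge\delta/2$, and $W\le\delta/16$ at the vertices;

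(iii) if $X\in Q$ is not a vertex and $|X-X'|\le1/4$, there is $\zeta\in\bar B_h$ such that $X\pm\zeta\in Q$ and
$$
\Delta_\zeta(U+W)(X)\ge D^2U(X')\zeta\cdot\zeta+\tfrac12\vartheta\delta h^2.
$$
\end{lemma}

\begin{proof}
Write $X=(x,z)$, where $x\in\bR^k$ and $z=(z_{ij})$ with $0\le i\le k$, $1\le j\le3$. Take $\chi\in C_0^\infty(B_1)$ in the $z$-space, equal to $1$ on $B_{1/2}$. For an integer $L$ set
$$
\Gamma=L\Big(\sum_{i=0}^kz_{i1}z_{i2}z_{i3}+\sum_{i=1}^kx_iz_{01}z_{i1}\Big),\qquad
U=\Gamma+\chi(z)u(x),
$$
$$
W=\max(W_1,W_2),\qquad W_1=w(x)-16\delta|z|^2,\qquad W_2=\vartheta\delta|X|^2.
$$
Then (i) and (ii) hold, and $W=W_2$ for $|X|_\infty\ge1$.

The matrix $D_z^2\Gamma(X)$ is linear in $X$ and has zero trace, and every coordinate of $LX$ is one of its entries. Hence its largest eigenvalue is at least $L|X|/N$. The function $u(x)D^2\chi(z)$ has Lipschitz constant $N$. We can therefore fix $L=L(k)$ so that, for all $X,X'$, the matrix $D_z^2U(X)-D_z^2U(X')$ has an eigenvalue at least $34|X-X'|$. If $\zeta$ is a corresponding eigenvector of length $h$ in the $z$-space, then
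\begin{equation}\label{label}
\Delta_\zeta U(X)-D^2U(X')\zeta\cdot\zeta\ge\big(34|X-X'|-Nh^2\big)h^2.
\end{equation}
We assume that $Nh^2\le\vartheta\delta$ here.

Let $|X|_\infty\le3/2$, so that $X\pm\zeta\in Q$ for all $\zeta\in\bar B_h$. There are three cases.

If $W(X)=W_2(X)$, then $\Delta_\zeta W(X)\ge2\vartheta\delta h^2$, and (iii) follows from \eqref{label}.

If $W(X)>W_2(X)$ and $|X-X'|\ge\delta$, then $\Delta_\zeta W(X)\ge-32\delta h^2$, and \eqref{label} again suffices.

If $W(X)>W_2(X)$ and $|X-X'|<\delta$, then $w(x)>0$, $|z|<1/4$, and $\chi(z)=\chi(z')=1$. Since $\Gamma$ is affine in $x$, we can take $\zeta=(\xi,0)$ with $\xi$ from Definition \ref{d.pair} (c).

Finally, let $|X|_\infty>3/2$. By $(*)$ there is $\zeta$ parallel to a coordinate axis with $h/2\le|\zeta|\le h$ and $X\pm\zeta\in Q$. Near $X$ and $X'$ we have $U=\Gamma$, and $\Gamma$ is affine in each variable. Both terms containing $U$ in (iii) thus vanish, while $\Delta_\zeta W(X)=2\vartheta\delta|\zeta|^2\ge\vartheta\delta h^2/2$.
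\end{proof}

\begin{proof}[Proof of Lemma \ref{l.step}]
Set $m=4(2l+3)$. We work in the space of points
$$
Z=(X,\tau,y)\in\bR^l\times\bR\times\bR^m,
$$
whose dimension is $36k+40$.

\smallskip
\emph{Step 1. States and their codes.}
Let $\cS$ be the set of all
$$
s=(X_s,\tau_s,P_s,q_s)\in\bZ^l\times n^{-1}\bZ\times\bZ^l\times\bZ
$$
such that $|X_s|,|\tau_s|,|P_s|\le2n$ and $|q_s|$ does not exceed the maximum of $|\Gamma|$ over the vertices. Define
$$
G_s(\xi)=q_s(1-\xi_1^2/4)+U(\xi),\qquad\xi\in\bR^l.
$$
Then $G_s(0)=q_s$ and $DG_s(0)=0$. At a vertex $e$ we have $G_s(e)=\Gamma(e)\in\bZ$ and $DG_s(e)\in\bZ^l$, with $|DG_s(e)|\le N_1$. The \emph{successor} of $s$ through $e$ is
$$
s^+=\big(X_s+e,\ \tau_s+P_s\cdot e/n,\ P_s+DG_s(e),\ G_s(e)\big).
$$
It belongs to $\cS$ if its first three components have norms at most $2n$. Fix $\lambda=\delta/N_2$ with $N_2$ so large that
\begin{equation}\label{lam}
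24\lambda\le\vartheta\delta,\qquad64(m+1)\lambda\le\delta,\qquad16(N_1^2+1)\lambda\le\delta.
\end{equation}

The set $\cS$ has at most $Nn^{2l+2}\le n^{2l+3}$ elements. So we can assign distinct words $\hat c(s)\in\{0,1/n,\dots,(n-1)/n\}^{2l+3}$ to the states, with $\hat c(0)=0$. Let $c(s)\in\bR^m$ consist of four copies of $\hat c(s)$. For $b\in n^{-1}\bZ^m$, reduce $b$ modulo $1$ and split it into four blocks. Let $S(b)$ be a state whose word occurs in at least two blocks, or an arbitrary state if there is none. Congruences below are modulo $1$. We have $S(b)=s$ if $b\equiv c(s)$. Furthermore, for any $j$,
\begin{equation}\label{dec}
\begin{gathered}
\text{if }b_i\equiv c_i(s^+)\text{ for }i<j\text{ and }b_i\equiv c_i(s)\text{ for }i>j,\\
\text{then }S(b)\in\{s,s^+\}.
\end{gathered}
\end{equation}
Indeed, each of the three blocks not containing the index $j$ equals $\hat c(s)$ or $\hat c(s^+)$.

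\smallskip
\emph{Step 2. The function $\bar u$.}
Take $\chi_1\in C_0^\infty((-4,4)^{1+l})$ equal to $1$ on $[-3,3]^{1+l}$. For $s\in\cS$ write
$$
\xi=X-X_s,\qquad\omega=P_s\cdot\xi-n(\tau-\tau_s),
$$
and set
$$
u_s(X,\tau)=\chi_1(\omega,\xi)\big[\omega+G_s(\xi+2\lambda P_s)\big].
$$
Then $|u_s|\le N$, $|Du_s|\le Nn$, and $\|D^2u_s\|\le N(M+n^2)$.

Take a nonnegative $\eta\in C_0^\infty(-3/4,3/4)$, equal to $1$ on $[-1/4,1/4]$, whose integer translates sum to $1$. Define
$$
\bar u(Z)=n\tau+\sum_{b\in n^{-1}\bZ^m}u_{S(b)}(X,\tau)\prod_{i=1}^m\eta\big(n(y_i-b_i)\big).
$$
Near the origin $\bar u=U(X)$, and hence
\begin{equation}\label{ubar}
\bar u(0)=0,\quad D\bar u(0)=0,\quad|D\bar u|\le Nn,\quad\|D^2\bar u\|\le N(M+n^2).
\end{equation}

Suppose that $s^+\in\cS$ is a successor of $s$, and let $F=u_{s^+}-u_s$. Both cutoffs equal $1$ in the ball of radius $n\delta$ about $(X_{s^+},\tau_{s^+})$, so $\|D^2F\|\le NM$ there. If the shifts $2\lambda P_s$ and $2\lambda P_{s^+}$ were absent, $F$ and $DF$ would vanish at the center, by the definition of $s^+$. The shifts have length at most $n\delta$. Therefore in this ball
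\begin{equation}\label{F}
|F|+|DF|\le NMn\delta.
\end{equation}

\smallskip
\emph{Step 3. The function $\bar w$.}
We introduce two kinds of sets $\Pi$, called pieces, each carrying a function $w_\Pi$.

A \emph{cell} is determined by $s\in\cS$ and $b\equiv c(s)$. It consists of the points
$$
Z=(X_s+\xi,\ \tau_s+P_s\cdot\xi/n,\ b),\qquad\xi\in Q.
$$
Its terminal points are those for which $\xi$ is a vertex. On the cell we set
$$
w_\Pi(Z)=\lambda\big(n^2-|Z|^2-|P_s|^2\big)+W(\xi)+G_s(\xi)-G_s(\xi+2\lambda P_s).
$$

An \emph{edge of type} $j\in\{1,\dots,m\}$ is determined by $s\in\cS$, a successor $s^+\in\cS$, and a point $b$ with $b_i\equiv c_i(s^+)$ for $i\le j$ and $b_i\equiv c_i(s)$ for $i>j$. It consists of the points
$$
Z=(X_{s^+},\ \tau_{s^+},\ b+te_j),\qquad t\in[0,1]_h.
$$
Its terminal points are those with $t=0$ or $t=1$. On the edge we set
$$
w_\Pi(Z)=\lambda\big(n^2-|Z|^2-|P_{s^+}|^2\big)+\delta/8+8j\lambda+7\lambda t^2.
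$$

Each point belongs to finitely many pieces. Let $\bar w(Z)$ be the largest of $0$ and the numbers $w_\Pi(Z)$ with $\Pi\ni Z$. On every piece
$$
w_\Pi\le\lambda\big(n^2+Nn-|Z|^2-|P|^2\big),
$$
where $P=P_s$ for a cell and $P=P_{s^+}$ for an edge. Hence $|Z|,|P|\le3n/2$ wherever $w_\Pi>0$. Using also the cell with $s=0$ and $b=0$, we get
\begin{equation}\label{wbar}
0\le\bar w\le2\lambda n^2,\qquad\bar w(0)\ge\lambda n^2,\qquad\bar w=0\text{ outside }\bar B_{3n/2}.
\end{equation}

\smallskip
\emph{Step 4. If $\bar w(Z)=w_\Pi(Z)>0$, then $Z$ is not a terminal point of $\Pi$.}
Suppose that it is. We find another piece through $Z$ whose function is strictly larger at $Z$, which is a contradiction. Note that $NM\lambda^2n^2\le\lambda$ by \eqref{param}.

Let $\Pi$ be a cell, let $\xi=e$ be a vertex, and let $s^+$ be the successor through $e$. Since $|Z|,|P_s|\le3n/2$, we have $s^+\in\cS$. By Taylor's formula,
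\begin{align*}
-\lambda|P_s|^2+G_s(e)-G_s(e+2\lambda P_s)
&\le-\lambda|P_s|^2-2\lambda P_s\cdot DG_s(e)+\lambda\\
&\le-\lambda|P_{s^+}|^2+(N_1^2+1)\lambda.
\end{align*}
Put $I=\lambda(n^2-|Z|^2-|P_{s^+}|^2)$. By Lemma \ref{l.box} (ii) and \eqref{lam}, $w_\Pi(Z)\le I+\delta/8$. Since $n^{-1}\bZ\cap[0,1]\subset[0,1]_h$, the point $Z$ lies on an edge of type $1$ from $s$ to $s^+$. The value there is at least $I+\delta/8+8\lambda$.

Let $\Pi$ be an edge of type $j<m$. Then $w_\Pi(Z)\le I+\delta/8+(8j+7)\lambda$. The point $Z$ lies on an edge of type $j+1$ with the same $s$ and $s^+$, where the value is at least $I+\delta/8+(8j+8)\lambda$.

Let $\Pi$ be an edge of type $m$. Then $w_\Pi(Z)\le I+\delta/4$ by \eqref{lam}. The point $Z$ is the center $\xi=0$ of a cell with state $s^+$. Since $DG_{s^+}(0)=0$, the value there is at least
$$
I+W(0)-NM\lambda^2n^2\ge I+\delta/2-\lambda>I+\delta/4.
$$

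\smallskip
\emph{Step 5. If $\bar w(Z)>0$ and $|Z-Z'|\le n\delta$, there is $\bar\zeta\in\bar B_{3h}$ with}
\begin{equation}\label{goal}
\Delta_{\bar\zeta}(\bar u+\bar w)(Z)\ge D^2\bar u(Z')\bar\zeta\cdot\bar\zeta+2\lambda h^2.
\end{equation}
Take $\Pi$ with $\bar w(Z)=w_\Pi(Z)$. We will have $Z\pm\bar\zeta\in\Pi$, so it is enough to prove \eqref{goal} with $w_\Pi$ in place of $\bar w$.

Let $\Pi$ be a cell. In the $2n\delta$-neighborhood of $\Pi$, the function $\bar u$ equals $G_s(\xi+2\lambda P_s)$ plus an affine function. On $\Pi$ itself, $\bar u+w_\Pi$ equals $(U+W)(\xi)-q_s\xi_1^2/4-\lambda|Z|^2$ plus an affine function. By Step 4, $\xi$ is not a vertex. Apply Lemma \ref{l.box} (iii) to the points $\xi$ and $X'-X_s+2\lambda P_s$, where $X'$ is the first component of $Z'$. With the resulting $\zeta$ put
$$
\bar\zeta=(\zeta,P_s\cdot\zeta/n,0),
$$
so that $|\bar\zeta|^2\le5h^2$. The terms containing $q_s$ cancel, and
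$$
\Delta_{\bar\zeta}(\bar u+w_\Pi)(Z)-D^2\bar u(Z')\bar\zeta\cdot\bar\zeta
\ge\tfrac12\vartheta\delta h^2-10\lambda h^2\ge2\lambda h^2.
$$

Let $\Pi$ be an edge of type $j$. By Step 4 and $(*)$, there is $\bar\zeta$ parallel to the $y_j$-axis with $h/2\le|\bar\zeta|\le h$ and $Z\pm\bar\zeta\in\Pi$. We have
$$
\Delta_{\bar\zeta}w_\Pi(Z)=12\lambda|\bar\zeta|^2\ge3\lambda h^2.
$$
Within distance $1/(4n)$ of the segment spanned by $\Pi$, only the lattice points $b$ on this segment contribute to $\bar u$. By \eqref{dec}, there
$$
\bar u=n\tau+u_s(X,\tau)+\theta(y_j)F(X,\tau),
$$
where $\theta$ is smooth, $|\theta''|\le Nn^2$, and $|\theta'''|\le Nn^3$. Using \eqref{F} and then \eqref{param}, we obtain
$$
\big|\Delta_{\bar\zeta}\bar u(Z)-D^2\bar u(Z')\bar\zeta\cdot\bar\zeta\big|
\le NMn^4(h+n\delta)\delta h^2\le Nn^{-1}\delta h^2\le\lambda h^2.
$$
So \eqref{goal} holds in this case too.

\smallskip
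\emph{Step 6. Rescaling.}
Take $\chi_2\in C_0^\infty(B_1)$ equal to $1$ on $B_{2/3}$, and set
$$
u^\sharp(Z)=\frac{\chi_2(Z)\bar u(3nZ)}{N_3n^2},\qquad
w^\sharp(Z)=\frac{\bar w(3nZ)}{N_3n^2},\qquad
\delta^\sharp=\frac{2\lambda}{N_3},\qquad h^\sharp=\frac hn.
$$
If $N_3$ is large, \eqref{ubar} gives condition (a) of Definition \ref{d.pair}, with $N(M+n^2)$ in place of $M$. Condition (b) follows from \eqref{wbar}. Since $3n\delta^\sharp\le n\delta$, condition (c) follows from \eqref{goal} with $\xi=\bar\zeta/(3n)$. Finally, enlarging $N_3$ if necessary, we may use $N'=N_2N_3/2$ in both parameters of the new pair.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ02} G. Barles and E.R. Jakobsen, \emph{On the convergence rate of approximation schemes for Hamilton--Jacobi--Bellman equations}, M2AN Math. Model. Numer. Anal. 36 (2002), 33--54.

\bibitem{BJ05} G. Barles and E.R. Jakobsen, \emph{Error bounds for monotone approximation schemes for Hamilton--Jacobi--Bellman equations}, SIAM J. Numer. Anal. 43 (2005), 540--558.

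\bibitem{BS} G. Barles and P.E. Souganidis, \emph{Convergence of approximation schemes for fully nonlinear second order equations}, Asymptotic Anal. 4 (1991), 271--283.

\bibitem{BCJ} I.H. Biswas, I. Chowdhury, and E.R. Jakobsen, \emph{On the rate of convergence for monotone numerical schemes for nonlocal Isaacs equations}, SIAM J. Numer. Anal. 57 (2019); arXiv:1709.07743.

\bibitem{BMZ} J.F. Bonnans, S. Maroso, and H. Zidani, \emph{Error estimates for stochastic differential games: the adverse stopping case}, IMA J. Numer. Anal. 26 (2006), 188--212.

\bibitem{CS} L.A. Caffarelli and P.E. Souganidis, \emph{A rate of convergence for monotone finite difference approximations to fully nonlinear, uniformly elliptic PDEs}, Comm. Pure Appl. Math. 61 (2008), 1--17.

\bibitem{CF} F. Camilli and M. Falcone, \emph{An approximation scheme for the optimal control of diffusion processes}, RAIRO Mod\'el. Math. Anal. Num\'er. 29 (1995), 97--122.

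\bibitem{CIL} M.G. Crandall, H. Ishii, and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{CL} M.G. Crandall and P.-L. Lions, \emph{Two approximations of solutions of Hamilton--Jacobi equations}, Math. Comp. 43 (1984), 1--19.

\bibitem{DJ} K. Debrabant and E.R. Jakobsen, \emph{Semi-Lagrangian schemes for linear and fully non-linear diffusion equations}, Math. Comp. 82 (2013), 1433--1462.

\bibitem{Gl} I.L. Glicksberg, \emph{A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points}, Proc. Amer. Math. Soc. 3 (1952), 170--174.

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{Ja04} E.R. Jakobsen, \emph{On error bounds for approximation schemes for non-convex degenerate elliptic equations}, BIT 44 (2004), 269--285.

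\bibitem{Ja06} E.R. Jakobsen, \emph{On error bounds for monotone approximation schemes for multi-dimensional Isaacs equations}, Asymptot. Anal. 49 (2006); arXiv:math/0409389.

\bibitem{JK} E.R. Jakobsen and K.H. Karlsen, \emph{Continuous dependence estimates for viscosity solutions of fully nonlinear degenerate elliptic equations}, Electron. J. Differential Equations 2002, No. 39.

\bibitem{Kr00} N.V. Krylov, \emph{On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients}, Probab. Theory Related Fields 117 (2000), 1--16.

\bibitem{Kr05} N.V. Krylov, \emph{The rate of convergence of finite-difference approximations for Bellman equations with Lipschitz coefficients}, Appl. Math. Optim. 52 (2005), 365--399.

\bibitem{Kr12} N.V. Krylov, \emph{On $C^{1+\alpha}$ regularity of solutions of Isaacs parabolic equations with VMO coefficients}, arXiv:1211.4882.

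\bibitem{Kr15} N.V. Krylov, \emph{On the rate of convergence of finite-difference approximations for elliptic Isaacs equations in smooth domains}, Comm. Partial Differential Equations 40 (2015); arXiv:1402.0252.

\bibitem{Kr14} N.V. Krylov, \emph{To the theory of viscosity solutions for uniformly elliptic Isaacs equations}, J. Funct. Anal. 267 (2014); arXiv:1404.1629.

\bibitem{MPW} R.J. McCann, B. Pass, and M. Warren, \emph{Rectifiability of optimal transportation plans}, Canad. J. Math. 64 (2012), 924--934.

\bibitem{NV} N. Nadirashvili and S. Vl\u adu\c t, \emph{Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

\bibitem{NSZ} M. Neilan, A.J. Salgado, and W. Zhang, \emph{Numerical analysis of strongly nonlinear PDEs}, Acta Numer. 26 (2017); arXiv:1610.07992.

\bibitem{Tu} O. Turanova, \emph{Error estimates for approximations of nonhomogeneous nonlinear uniformly elliptic equations}, Calc. Var. Partial Differential Equations 54 (2015); arXiv:1309.4343.

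\bibitem{Vi} C. Villani, \emph{Topics in optimal transportation}, Graduate Studies in Mathematics 58, Amer. Math. Soc., Providence, RI, 2003.

\end{thebibliography}

\end{document}
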